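\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{thrm}[proposition]{Theorem}

\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title[Weil-Petersson metrics and negative curvature]{Weil-Petersson metrics, Hassett spaces and negatively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deligne and Mostow obtained ball quotients from weighted points on the sphere when the weights have sum $2$ and satisfy an integrality condition. We prove that negative curvature persists when the sum is larger than $2$. In any genus, the integrality condition makes the Weil-Petersson metric of conical hyperbolic surfaces extend across collisions of cone points as a negatively curved K\"ahler orbifold metric. We list the resulting compact orbifolds of dimension at least three. None is a ball quotient. One is covered by a negatively curved K\"ahler fourfold which violates a Chern number inequality satisfied by all fourfolds of Mostow-Siu type, including those of Stover and Toledo. Another shows that the mapping class group of the seven-pointed sphere modulo fifth powers of half twists is a hyperbolic group with boundary $S^7$.
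\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hyperbolic metrics with cone angles $2\pi(1-a_1),\dots,2\pi(1-a_n)$ define a Weil-Petersson metric on $\cM_{g,n}$ which is K\"ahler and depends on the weights $\ba=(a_1,\dots,a_n)$ \cite{TZ,ST}. Anagnostou, Mullane and Norbury \cite{AMN} calculated its volume by intersection theory on Hassett's compactification $\overline{\cM}_{g,\ba}$ \cite{Has}, where cone points of small total weight may collide. In this paper we study the metric itself near these collisions, and use it to construct compact K\"ahler manifolds of negative sectional curvature.

Few such manifolds are known beyond quotients of the complex ball. Mostow and Siu \cite{MS} found the first, in dimension two. Zheng \cite{Zh1,Zh2} gave more surfaces, Deraux \cite{Der} reached dimension three, and Stover and Toledo \cite{StT} reached every dimension using cyclic branched covers of ball quotients.

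We say that a compact K\"ahler manifold $Z$ of dimension $d$ has \emph{Mostow-Siu type} if there is a holomorphic map from its universal cover to the ball $\mathbb{B}^d$, equivariant for some homomorphism $\pi_1(Z)\to PU(d,1)$, with two properties. It has the local form $(z_1^{e_1},\dots,z_d^{e_d})$, and its ramification locus is the preimage of a simple normal crossing divisor in $Z$, each branch of which is sent into a totally geodesic hypersurface. Ball quotients, the surfaces of \cite{MS} and the manifolds of \cite{StT} have this type.

A K\"ahler metric has \emph{very strongly negative} curvature if locally there is a constant $c>0$ such that
\begin{equation}\label{vsn}
Q(\xi):=-\sum R_{i\bar jk\bar l}\,\xi^{ij}\,\overline{\xi^{lk}}\geq c|\xi|^2\qquad\text{for all }\xi\in T^{1,0}\otimes T^{0,1}.
\end{equation}
This implies strong negativity in the sense of Siu \cite{Siu}. Taking $\xi=\mu\otimes\bar\nu-\nu\otimes\bar\mu$ shows that it implies negative sectional curvature.

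\begin{theorem}\label{fourfold}
There is a compact K\"ahler fourfold $Y$ of very strongly negative curvature with
\[ 8c_1^4-29c_1^2c_2+45c_1c_3<0.\]
This Chern number is non-negative for every fourfold of Mostow-Siu type. No finite unramified cover of $Y$ is homotopy equivalent to a manifold of Mostow-Siu type.
\end{theorem}

The fourfold $Y$ covers a moduli space of hyperbolic spheres with seven cone points, and is a special case of the following construction. Let $\ba\in(0,1)^n$, write $a(S)=\sum_{i\in S}a_i$ and $|\ba|=\sum a_i$, and assume throughout that $2g-2+|\ba|>0$. Call $S\subset\{1,\dots,n\}$ \emph{light} if $a(S)<1$. Let $\cM^\circ_{g,\ba}\subset\overline{\cM}_{g,\ba}$ be the open set of smooth curves on which every set of coincident points is light. Let $\Sigma$ be the group of permutations which preserve the weights. Mostow's integrality condition \cite{Mos} requires that for each light pair $\{i,j\}$,
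\begin{equation}\label{INT}
m_{ij}:=\begin{cases}1/(1-a_i-a_j)&\text{if }a_i\neq a_j\\ 2/(1-a_i-a_j)&\text{if }a_i=a_j\end{cases}\qquad\text{is an integer.}
\end{equation}
Under this condition there is a complex orbifold $\cX_{g,\ba}$, obtained from $[\cM^\circ_{g,\ba}/\Sigma]$ by assigning order $m_{ij}$ to the divisor where $x_i=x_j$. Its charts are described in Section~\ref{sec:laur}.

\begin{theorem}\label{extension}
Let $\ba$ satisfy \eqref{INT}. The Weil-Petersson metric extends to a K\"ahler metric on $\cX_{g,\ba}$. In orbifold charts its coefficients lie in $W^{2,p}_{\mathrm{loc}}$ for every $p<\infty$, hence are $C^1$, and its curvature satisfies \eqref{vsn} almost everywhere with a locally uniform $c>0$.
\end{theorem}

For $g=0$, the orbifold fundamental group $\Gamma_\ba$ of $\cX_{0,\ba}$ is the group of weight-preserving mapping classes modulo the $m_{ij}$th powers of the twists around light pairs. The twist is a half twist if $a_i=a_j$ and a Dehn twist otherwise. On the boundary $|\ba|=2$ of the space of weights these orbifolds are the ball quotients of Deligne and Mostow \cite{DM,Mos,Thu}. The next theorem treats $|\ba|>2$.

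\begin{theorem}\label{compact}
Let $n\geq5$ and $|\ba|>2$, and let $\ba$ satisfy \eqref{INT}.
\begin{enumerate}
\item If $\cX_{0,\ba}$ is compact, then its Weil-Petersson metric is a $C^1$ limit of smooth orbifold K\"ahler metrics of very strongly negative curvature. Its universal cover is a contractible manifold, and $\Gamma_\ba$ is a hyperbolic group with boundary $S^{2n-7}$.
\item For $n\geq6$, the orbifold $\cX_{0,\ba}$ is compact exactly when $\ba$ is a permutation of an entry of Table~\ref{table}. In none of these cases is the universal cover biholomorphic to the ball.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{c|l|l}
dimension&$\ba$&parameter\\ \hline
4&$(\frac3{10})^{[6]},\ b$&$b=\frac3{10},\frac{11}{30}$\\
4&$(\frac16)^{[5]},\ b,\ \frac{19}{30}$&$b=\frac7{12},\frac{19}{30}$\\ \hline
3&$\frac1m,\ (\frac12-\frac1m)^{[5]}$&$m\geq9$\\
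3&$(\frac3{10})^{[5]},\ \frac7{10}-\frac1m$&$m\geq6$\\
3&$(\frac16)^{[4]},\ \frac7{12},\ \frac56-\frac1m$&$m\geq13$\\
3&$(\frac16)^{[4]},\ \frac{19}{30},\ \frac56-\frac1m$&$m\geq8$\\
3&$(\frac16)^{[3]},\ \frac13,\ b,\ \frac{19}{30}$&$b=\frac7{12},\frac{19}{30}$\\
3&$\frac15,\ (\frac3{10})^{[4]},\ b$&$b=\frac{19}{30},\frac{27}{40},\frac{31}{45}$\\
3&$(\frac3{10})^{[4]},\ \frac{11}{30},\ b$&$b=\frac8{15},\frac35,\frac{37}{60},\frac{22}{35}$
\end{tabular}
\medskip
\caption{The compact cases with $n\geq6$. Here $x^{[k]}$ denotes $k$ copies of $x$, and $m$ is an integer.}\label{table}
\end{table}

Let $\Gamma_{n,k}$ be the mapping class group of the sphere with $n$ unordered marked points modulo $k$th powers of half twists. For even $n$, linear representations show that it is usually infinite \cite{Sty,Mas}. Yuasa \cite[Question 3.8]{Yua} asked whether it is infinite when $n$ and $k$ are both odd. Equal weights answer this in the following cases.

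\begin{maincor}\label{groups}
The group $\Gamma_{7,5}$ is hyperbolic with boundary $S^7$, and $\Gamma_{5,k}$ is hyperbolic with boundary $S^3$ for every $k\geq11$. Every homomorphism $\Gamma_{7,5}\to PGL(5,\bc)$, and so every homomorphism $\Gamma_{7,5}\to PU(4,1)$, is trivial.
\end{maincor}

The negativity in Theorem~\ref{extension} comes from the curvature formula of Tromba and Wolpert \cite{Tro,Wol}, which Schumacher and Trapani \cite{ST} proved for cone surfaces with all $a_i>1/2$. The deduction of strong negativity from such a formula is due to Schumacher \cite{Sch}; see also \cite{Wu}. Points of weight greater than $1/2$ never collide, and the analysis at collisions is the new part of the proof. The flat model used there is the counterpart, for total weight less than $1$, of the description of the Deligne-Mostow metric as a Weil-Petersson metric \cite{Wan}.

Some low-dimensional cases of Theorem~\ref{compact} overlap with earlier work. For $n=5$ they include quotients of Hirzebruch's Kummer covers, whose curvature was studied by Zheng \cite{Zh2}. Hyperbolicity of $\Gamma_{5,k}$ for sufficiently divisible $k$ is proven in \cite{DHS}. Some of the threefolds in Table~\ref{table} are branched over Deligne-Mostow quotients. Of the four orbifolds of dimension four, we construct a finite manifold cover for only one.

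Section~\ref{sec:charts} describes the orbifold charts and extends the curvature formula to all weights. Theorem~\ref{extension} and the first part of Theorem~\ref{compact} are proven in Section~\ref{sec:main}. Section~\ref{sec:calc} contains the calculations in genus zero which give the second part of Theorem~\ref{compact}, Theorem~\ref{fourfold} and Corollary~\ref{groups}.

\section{Orbifold charts and the Weil-Petersson metric}\label{sec:charts}

\subsection{Coordinates on Hassett's spaces}\label{sec:coord}
Fix a point $(C,x_1,\dots,x_n)$ of $\cM^\circ_{g,\ba}$. It partitions $\{1,\dots,n\}$ into light \emph{clusters} $S$, located at distinct points $y_S\in C$. Let $(C_s,y_S)_{s\in B}$ be the Kuranishi family of the pointed curve $(C,y_S)$. Near each $y_S$ choose a fibre coordinate $z$, holomorphic in $s$, with range $|z|<3$. We take these discs to be disjoint. Put
\[V_S=\Big\{t\in\bc^S\ \Big|\ \sum_{i\in S}a_it_i=0\Big\}.\]
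Placing $x_i$ at $z=t_i$ makes $(s,t)\in B\times\prod_SV_S$ into local coordinates on $\cM^\circ_{g,\ba}$. We fix a smooth trivialisation of the family $C_s$ which preserves the coordinates $z$, and a smooth area form $dA$ which is Euclidean on the discs.

\subsection{Lauricella coordinates}\label{sec:laur}
Let $S$ be light with $|S|\geq2$, and let $\Sigma_S$ be the group of weight-preserving permutations of $S$. On the set $V_S^\circ\subset V_S$ where the $t_i$ are distinct, integrate the multivalued form
\[\vartheta=\prod_{i\in S}(z-t_i)^{-a_i}dz\]
along the $|S|-1$ segments of an arc through the $t_i$. This gives a multivalued local biholomorphism $w:V^\circ_S\to\bc^{|S|-1}$, homogeneous of degree $1-a(S)$. The following is the elliptic case of the theory of Deligne and Mostow; see \cite{Loo} for an exposition.

\begin{thrm}[\cite{DM,Mos}]\label{elliptic}
If \eqref{INT} holds for all pairs in $S$, then the monodromy group $W_S$ of $w$ over $V_S^\circ/\Sigma_S$ is a finite complex reflection group, and $w$ induces an isomorphism $V_S/\Sigma_S\cong\bc^{|S|-1}/W_S$. The twist around $\{i,j\}$ acts as a reflection with eigenvalue $e^{\pm2\pi\sqrt{-1}/m_{ij}}$.
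\end{thrm}

The order of a reflection group is the product of its degrees, so homogeneity gives
\begin{equation}\label{order}
|\Sigma_S|/|W_S|=(1-a(S))^{|S|-1}.
\end{equation}
The orbifold charts of $\cX_{g,\ba}$ are neighbourhoods of the origin in $B\times\prod_S\bc^{|S|-1}$, with coordinates $(s,w)$. Each is the universal cover of a neighbourhood in $[\cM^\circ_{g,\ba}/\Sigma]$ branched to the orders $m_{ij}$. Hence automorphisms lift to the charts and the charts are compatible, as in \cite{Mos}.

A covector on $V_S$ can be written uniquely as $\sum c_idt_i$ with $\sum c_i=0$. We identify it with $\psi=\sum c_i/(z-t_i)=O(z^{-2})$ and set
\[N(\psi)=\int_\bc|\psi|^2\prod_{i\in S}|z-t_i|^{2a_i}\,dx\,dy.\]
The integral converges at infinity because $S$ is light.

\begin{lemma}\label{flat}
The Hermitian form $N$ has constant coefficients in the coframe $dw$.
\end{lemma}

\begin{proof}
Let $L$ be the unitary rank one local system on $\bc\setminus\{t_i\}$ in which $\vartheta$ takes values. Its monodromy is non-trivial at each $t_i$ and at $\infty$. So $H^1(L)=H^1_c(L)$, and $H^1(L)$, $H^1(L^\vee)$ form dual flat bundles over $V_S^\circ$. The functions $w$ are the coordinates of $[\vartheta]\in H^1(L)$ in a flat frame.

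The form $\beta=\psi\,dz^2/\vartheta$ is holomorphic and square integrable with values in $L^\vee$. Thus $N(\psi)=\frac{\sqrt{-1}}2\int\beta\wedge\bar\beta$ is the value on $[\beta]$ of the flat Hermitian intersection form \cite[\S2]{DM}.

Let $\tau$ be a tangent vector to $V_S^\circ$. Near $t_i$ the form $\partial_\tau\vartheta$ has the primitive $(-\tau_i+O(z-t_i))\vartheta/dz$, and near $\infty$ it has a primitive which is $O(z^{-a(S)})$. The cup product of $[\partial_\tau\vartheta]$ with $[\beta]$ is $\pm2\pi\sqrt{-1}$ times the sum of the residues of these primitives multiplied by $\beta$. There is no residue at $\infty$, so the sum is $-\sum c_i\tau_i$. Hence $dw$ identifies the covector $\psi$ with a fixed multiple of $[\beta]$, and the lemma follows.
\end{proof}

\subsection{The curvature formula}
At a point of $\cM_{g,n}$, let $\rho\,dA$ be the area form of the conical hyperbolic metric \cite{McO}. The cotangent space consists of quadratic differentials $\varphi$ with at most simple poles at the $x_i$. The Weil-Petersson norm is
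\[\|\varphi\|^2=\int|\varphi|^2\rho^{-1}dA,\]
where $|\varphi|$ is measured in the conformal metric with area form $dA$. Tangent vectors are identified with harmonic Beltrami differentials $\mu=\bar\varphi/(\rho\,dA)$. For all weights, this metric is smooth and K\"ahler on $\cM_{g,n}$ \cite{ST}.

Let $\Delta\geq0$ be the Laplacian of the conformal metric with area form $dA$. Define $u=Pf$ by
\[\Delta u+2\rho u=\rho f.\]
The operator $P$ is self-adjoint and positive with respect to $\rho\,dA$.

\begin{proposition}\label{curv}
For all weights, and up to a positive normalising constant,
\begin{equation}\label{TW}
R_{i\bar jk\bar l}=-\int P(\mu_i\bar\mu_j)\,\mu_k\bar\mu_l\,\rho\,dA-\int P(\mu_i\bar\mu_l)\,\mu_k\bar\mu_j\,\rho\,dA.
\end{equation}
\end{proposition}

\begin{proof}
This is proven in \cite{ST} when all $a_i>1/2$. The space of weights is convex, so it is enough to show that both sides are real analytic in $\ba$ at a fixed point of $\cM_{g,n}$.

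Use the trivialisation of Section~\ref{sec:coord}, where now every cluster is a single point. Let $r_i$ be smooth and positive away from $x_i$ and equal to $|z|^2$ near $x_i$. Write $\rho=e^v\prod r_i^{-a_i}$. The curvature equation is
\[\Delta_sv+2e^v\prod r_i^{-a_i}=\kappa(s,\ba),\]
where $\kappa$ is smooth, and is affine in $\ba$. Let $\ba$ vary in a small complex neighbourhood of a given weight, and take $p>1$ close to $1$. The equation defines a map $W^{2,p}\to L^p$ which is smooth in all variables and holomorphic in $(\ba,v)$. Its derivative in $v$ at the given solution is the isomorphism $\Delta_s+2\rho$. By the implicit function theorem, $v\in W^{2,p}\subset C^0$ and all its $s$-derivatives are holomorphic in $\ba$.

The functions $|z|^{2a_i-2}$ also depend holomorphically on $\ba$ in $L^p$. So for a holomorphic frame $\varphi_i$, the densities $\varphi_i\bar\varphi_j/\rho\in L^p$ and their $s$-derivatives are analytic in $\ba$. So is $(\Delta+2\rho)^{-1}:L^p\to C^0$. Both sides of \eqref{TW} are therefore analytic.
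\end{proof}

\section{Proofs of main results}\label{sec:main}

We work in the coordinates of Section~\ref{sec:coord}, with $(s,t)$ small and the $t_i$ in each cluster distinct. The positive constants $c$ and $C$, and those implicit in $\asymp$, do not depend on $(s,t)$. Fix $p_0>1$ with $p_0\,a(S)<1$ for all clusters and $p_0(1-a_i)<1$ for all $i$. Fix a smooth cutoff $\chi(z)$ equal to $1$ on $|z|\leq1$ and supported in $|z|<2$.

\subsection{Estimates on the fibres}
Let $m_t$ equal $\prod_{i\in S}|z-t_i|^{-2a_i\chi(z)}$ on the disc of each cluster $S$, and $1$ elsewhere. Since $\prod_{i\in S}|z-t_i|^{-2a_i}\leq\sum_{i\in S}|z-t_i|^{-2a(S)}$, the functions $m_t$ are bounded in $L^{p_0}$. The Green function $P_0(x,y)$ of $\Delta$ is bounded below, and $P_0(x,\cdot)$ is bounded in $L^r$ for each $r<\infty$, uniformly in $x$ and $s$.

\begin{lemma}\label{fibre}
We have $\rho\asymp m_t$. If $f\geq0$ and $\int f\rho\,dA=1$, then for $1<p\leq p_0$,
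\[c\leq Pf\leq C_p\|\rho f\|_{L^p}.\]
In particular the kernel of $P$ with respect to $\rho\,dA$ satisfies $P(x,y)\geq c$.
\end{lemma}

\begin{proof}
Write $\rho=e^vm_t$. Then $\Delta v+2e^vm_t=\kappa$, where $\kappa$ is uniformly bounded and $\int\kappa\,dA=4\pi(2g-2+|\ba|)>0$. Let $\lambda=\int\kappa\,dA/\int m_t\,dA\asymp1$. The mean zero solution of $\Delta v_0=\kappa-\lambda m_t$ is uniformly bounded. The maximum principle applied to $\Delta(v-v_0)=(\lambda-2e^v)m_t$ gives $|v|\leq C$.

Let $\rho f\in L^p$ and $u=Pf\geq0$. Then $2\int\rho u\,dA=1$. Writing $\langle u\rangle$ for the mean with respect to $dA$, we have
\[u-\langle u\rangle=\int P_0(\cdot,y)(\rho f-2\rho u)\,dA.\]
So $u-\langle u\rangle$ is bounded in every $L^r$ with $r<\infty$, and pairing with $\rho$ gives $\langle u\rangle\leq C$. Since $P_0\geq-C$, the same formula gives $u\leq C+C_p\|\rho f\|_{L^p}$. This is the upper bound, as $\|\rho f\|_{L^1}=1$.

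For the lower bound we use Moser's argument. Put $\ell=\log(u+\delta)$ with $\delta>0$. Then $\Delta\ell\geq|\nabla\ell|^2-2\rho$. Integration gives $\int|\nabla\ell|^2dA\leq C$, and integration against $P_0+C\geq0$ gives $\ell\geq\langle\ell\rangle-C$. The H\"older and Moser-Trudinger inequalities give $\frac12\leq\int\rho e^\ell dA\leq Ce^{\langle\ell\rangle}$. Hence $u+\delta\geq c$, and we let $\delta\to0$.
\end{proof}

\subsection{The metric in an orbifold chart}
Let $G=(G_{i\bar j})$ be the matrix of the Weil-Petersson metric in the chart $(s,w)$. It is smooth away from the zero set of the holomorphic function
\[\mathfrak{d}=\prod_S\ \prod_{i,j\in S,\ i<j}(t_i-t_j)^2.\]

\begin{lemma}\label{bilip}
The matrices $G$ and $G^{-1}$ are bounded near the origin.
\end{lemma}

\begin{proof}
The vectors $\partial/\partial s_j$ are represented by smooth Beltrami differentials $\nu_j$ which vanish on the discs. Up to a universal constant, a quadratic differential $\varphi$ pairs with $\partial/\partial s_j$ to give $\xi_j=\int\varphi\nu_j$, and with $\partial/\partial t_i$ to give the residue $c_i$ of $\varphi/dz^2$ at $t_i$. Put $c_S=\sum_{i\in S}c_i$. On the disc of $S$ write
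\begin{equation}\label{decomp}
\varphi=(\psi_S+c_Sk_S+f_S)\,dz^2,\qquad k_S=\frac1{a(S)}\sum_{i\in S}\frac{a_i}{z-t_i},
\end{equation}
where $f_S$ is holomorphic and $\psi_S$ is a sum of simple poles with total residue zero. Since $\sum a_idt_i=0$, the restriction of $\varphi$ to $V_S$ is $\psi_S$. By Lemma~\ref{flat} we must show
\begin{equation}\label{compare}
\|\varphi\|\asymp E:=|\xi|+\sum_SN(\psi_S)^{1/2}.
\end{equation}

By Lemma~\ref{fibre}, the contribution of $|z|<2$ to $\|\varphi\|$ is comparable to the $L^2$ norm with weight $\prod|z-t_i|^{2a_i}$. In this norm $k_S$ is bounded. The function $z^2\psi_S$ is holomorphic on $|z|>1/2$, including $\infty$. So its supremum on $|z|\geq1$ is controlled by the weighted norm of $\psi_S$ on $|z|<2$, and this norm is comparable to $N(\psi_S)^{1/2}$.

The norm $\|\varphi\|$ controls $\varphi$ pointwise outside the discs $|z|<1$. It therefore controls $\xi$, and by Cauchy's formula it controls $c_S$ and $\sup_{|z|\leq2}|f_S|$. By \eqref{decomp} it controls $N(\psi_S)^{1/2}$. Thus $E\leq C\|\varphi\|$.

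Conversely, consider
\[\varphi'=\varphi-\sum_S\chi\cdot\big(\psi_S+c_S(k_S-1/z)\big)dz^2.\]
This is a smooth section of $K_{C_s}^2(\sum y_S)$, equal to $(c_S/z+f_S)dz^2$ on $|z|<1$, and $\int\varphi'\nu_j=\xi_j$. The $\nu_j$ give a basis of the dual of $H^0(K_{C_s}^2(\sum y_S))$. So the elliptic estimate for $\dbar$ on this line bundle gives
\[\sup|\varphi'|\leq C\big(\sup|\dbar\varphi'|+|\xi|\big)\leq C\Big(E+|t|\sum_S|c_S|\Big).\]
We have $|c_S|\leq C\sup|\varphi'|$, so for small $t$ the last term can be absorbed. Hence $E$ controls $c_S$, the functions $f_S$ on $|z|<1$, and $\varphi$ outside these discs. By \eqref{decomp}, $\|\varphi\|\leq CE$.
\end{proof}

\begin{lemma}\label{curvbounds}
On $\{\mathfrak d\neq0\}$ the inequality \eqref{vsn} holds with a uniform constant, and $|R|\leq C_\alpha|\mathfrak d|^{-\alpha}$ for every $\alpha>0$.
\end{lemma}

\begin{proof}
Put $F(x,y)=\sum\xi^{ij}\mu_i(x)\bar\mu_j(y)$ and $F_0(x)=F(x,x)$. With all integrals taken against $\rho\,dA$, Proposition~\ref{curv} and Lemma~\ref{fibre} give
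\[Q(\xi)=\int P(F_0)\overline{F_0}+\iint P(x,y)|F(x,y)|^2\geq c\iint|F(x,y)|^2=c|\xi|^2.\]

For the upper bound it is enough to bound holomorphic sectional curvatures. Let $\mu$ correspond to $\varphi$ with $\|\varphi\|=1$. Let $\delta$ be the least distance between two points $t_i$ of one cluster, so $|\mathfrak d|\leq\delta^2$. On the annulus $\delta/4<|z-t_i|<\delta/2$ we have $\rho^{-1}\geq c\delta^2$, which gives $|c_i|\leq C\delta^{-1}$. Hence $\rho|\mu|^2=|\varphi|^2/\rho$ is at most $C\delta^{-2}\sum|z-t_i|^{2a_i-2}$ on the discs, and is bounded elsewhere. Its $L^1$ norm is $1$ and its $L^{p_0}$ norm is at most $C\delta^{-2}$. By interpolation, its $L^p$ norm is at most $C\delta^{-2\alpha}$ when $p$ is close enough to $1$. Now \eqref{TW} and Lemma~\ref{fibre} give
\[|R(\mu,\bar\mu,\mu,\bar\mu)|\leq C\sup P(|\mu|^2)\leq C_\alpha\delta^{-2\alpha}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extension}]
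Small negative powers of $|\mathfrak d|$ are locally integrable. So $R\in L^p_{\rm loc}$ for all $p<\infty$ by Lemma~\ref{curvbounds}. Where $\mathfrak d\neq0$ we have
\begin{equation}\label{Rlocal}
R_{i\bar jk\bar l}=-\partial_k\partial_{\bar l}G_{i\bar j}+\sum G^{p\bar q}\,\partial_kG_{i\bar q}\,\partial_{\bar l}G_{p\bar j}.
\end{equation}
The inequality \eqref{vsn} gives $R_{i\bar ik\bar k}\leq0$. With Lemma~\ref{bilip} this yields
\[\sum_k\partial_k\partial_{\bar k}\operatorname{tr}G\geq c|\partial G|^2.\]
The bounded subharmonic function $\operatorname{tr}G$ extends across the hypersurface $\mathfrak d=0$, and its Laplacian has locally finite mass. Hence $A=G^{-1}\partial G$ lies in $L^2_{\rm loc}$.

An equation $\dbar u=f$ with $u\in L^2_{\rm loc}$ and $f\in L^1_{\rm loc}$ extends across an analytic hypersurface \cite[Ch.~VIII, Lemma 7.3]{Dem}. Apply this to each coefficient of $A$, whose $\dbar$ is given by the curvature, and in conjugate form to $\partial G=GA$. Each coefficient of $A$ is then a function whose distributional $\dbar$ lies in $L^p_{\rm loc}$ for all $p<\infty$. By elliptic regularity $A\in W^{1,p}_{\rm loc}$, and so $G\in W^{2,p}_{\rm loc}\subset C^1$ for large $p$. The extension is positive definite by Lemma~\ref{bilip} and K\"ahler by continuity. Lemma~\ref{curvbounds} gives the curvature bound.
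\end{proof}

\subsection{Smoothing}
\begin{proof}[Proof of Theorem~\ref{compact}(1)]
Let $\omega$ be the form given by Theorem~\ref{extension}. Choose finitely many orbifold charts with unitary group actions, invariant potentials $\phi_j$ for $\omega$, and a subordinate partition of unity $\chi_j$. By elliptic regularity $\phi_j\in W^{4,p}_{\rm loc}\subset C^3$. Let $\phi_j^\delta$ be the convolution of $\phi_j$ with a radial mollifier, and put
\[\omega_j^\delta=\sqrt{-1}\,\partial\dbar\phi_j^\delta,\qquad\omega^\delta=\omega+\sqrt{-1}\,\partial\dbar\sum_j\chi_j(\phi_j^\delta-\phi_j).\]
The form $\omega^\delta$ is smooth because the differences $\phi_j-\phi_k$ are pluriharmonic. As $\delta\to0$ we have $\phi_j^\delta\to\phi_j$ in $C^3$. So $\omega^\delta$ and $\omega_j^\delta$ tend to $\omega$ in $C^1$, and $\omega^\delta-\sum\chi_j\omega_j^\delta$ tends to $0$ in $C^2$.

In \eqref{Rlocal} the second derivatives enter linearly, and the remaining term is continuous in the $C^1$ topology. The terms in which a derivative falls on $\chi_j$ tend to zero, since $\sum\chi_j=1$. Hence
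\[R(\omega^\delta)=\sum_j\chi_jR(\omega_j^\delta)+o(1)\]
uniformly. For the same reason, in the $j$th chart $R(\omega_j^\delta)$ differs from the mollification of $R(\omega)$ by $o(1)$. For constant $\xi$ the inequality \eqref{vsn} is linear in $R$, so it survives mollification and convex combination up to $o(1)|\xi|^2$. Thus $\omega^\delta$ satisfies \eqref{vsn} for small $\delta$.

A compact Riemannian orbifold of non-positive curvature is developable \cite[Ch.~III.$\mathcal{G}$]{BH}. So $\Gamma_\ba$ acts properly and cocompactly on a Hadamard manifold of real dimension $2n-6$ with curvature bounded above by a negative constant. The remaining statements follow.
\end{proof}

\section{Chamber and Chern class calculations}\label{sec:calc}

In this section $g=0$ and $\eps=|\ba|-2>0$.

\subsection{Compact chambers}
The space $\cM^\circ_{0,\ba}$ is compact if and only if
\begin{equation}\label{C}
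\text{for every }S\subset\{1,\dots,n\},\text{ either }S\text{ or its complement is light.}
\end{equation}
Indeed, \eqref{C} excludes both nodes and clusters of weight $1$. If it fails for $S$, then bringing the points of $S$ together produces one of these in the limit.

\begin{proposition}\label{list}
For $n\geq6$, the weights which satisfy $|\ba|>2$, \eqref{INT} and \eqref{C} are the permutations of those in Table~\ref{table}.
\end{proposition}

\begin{proof}
A triple is light exactly when its three numbers $1-a_i-a_j$ have sum greater than $1$. Put $u_k=\frac12-\frac1k$. Solving this inequality under \eqref{INT} gives the following light triples, which form part of Schwarz's list:
\begin{gather*}
(\tfrac5{24},\tfrac7{24},\tfrac{11}{24}),\qquad(\tfrac{11}{60},\tfrac{19}{60},\tfrac{29}{60}),\qquad(\tfrac1k,u_k,u_k)\ \text{ for }k\geq5,\\
(\tfrac3{10},\tfrac3{10},b)\ \text{ for }b=\tfrac3{10},\tfrac{11}{30},\qquad(\tfrac14,\tfrac14,b)\ \text{ for }b=\tfrac14,\tfrac5{12},\\
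(\tfrac16,\tfrac16,b)\ \text{ for }b=\tfrac16,\tfrac13,\tfrac12,\tfrac7{12},\tfrac{19}{30}.
\end{gather*}
Order the weights increasingly and write sets as strings of indices. By \eqref{C}, one of any two disjoint sets is light, and no set has weight exactly $1$. Since $a(135)\leq a(246)$, the set $135$ is light, and so are $123$, $124$ and $125$. If $n\geq7$, then $246$ is light for the same reason. The triple $123$ is not one of the first two listed, because $a_1+2a_3\leq a(135)<1$. Four cases remain.

\emph{Case 1: $a_1=1/k$ and $a_2=\dots=a_5=u_k$ with $k\geq6$.} The set $345$ is not light, so its complement is. This forces $n=6$ and $a_6=u_k$. The inequality $|\ba|>2$ says $k\geq9$.

\emph{Case 2: $a_1\in\{\frac15,\frac3{10}\}$ and $a_2=\frac3{10}$.} By \eqref{INT}, the weight $\frac{11}{30}$ cannot be repeated or occur together with $\frac15$. So $a_3=a_4=\frac3{10}$ and $a_5\in\{\frac3{10},\frac{11}{30}\}$. The complement of $1234$ is light, so $n\leq7$. If $n=7$, then $a_5=a_6=\frac3{10}$ and $a_7\in\{\frac3{10},\frac{11}{30}\}$. Here $a_1=\frac3{10}$, since $a_1=\frac15$ would give $|\ba|=2$.

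If $n=6$, then $|\ba|>2$ gives $a_6>a_5$, and every pair is light. So $a_6=\frac7{10}-\frac1m$. When $a_1=\frac15$ we also need $\frac1m+\frac1{10}$ to be a unit fraction. With $|\ba|>2$ this gives $m=15,40,90$. When $a_5=\frac{11}{30}$ we need $\frac1m-\frac1{15}$ to be a unit fraction, so $m=6,10,12,14$. Otherwise the only condition is $m\geq6$.

\emph{Case 3: $a_1=a_2=\frac14$.} Since $135$ is light and $a(1234)\neq1$, we have $a_3=\frac14$ and $a_4=a_5=\frac5{12}$. The complement of $145$ is light. So $n=6$, $a_6=\frac5{12}$ and $|\ba|=2$, which is excluded.

\emph{Case 4: $a_1=a_2=\frac16$.} If $a_3>\frac16$, then $135$ is $(\frac16,\frac13,\frac13)$ and $a(345)=1$. So $a_3=\frac16$, and no weight equals $\frac12$.

Suppose $n\geq7$. The same argument for $246$ gives $a_4=\frac16$, so no weight equals $\frac13$. Since $126$ is light and $a(123456)\neq1$, we have $a_5\in\{\frac16,\frac7{12},\frac{19}{30}\}$ and $a_6\in\{\frac7{12},\frac{19}{30}\}$. The complement of $67$ is light, so $n=7$ and $a_5=\frac16$. The complement $457$ of $1236$ is light, and $|\ba|>2$ gives $a_7=\frac{19}{30}$.

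Suppose $n=6$. If $a_5=\frac16$ then $|\ba|<2$, and if $a_5=\frac13$ then some set has weight $1$. So $a_5\in\{\frac7{12},\frac{19}{30}\}$. The complements of $56$ and $1235$ are light. Hence either $a_4=\frac16$ and $a_6=\frac56-\frac1m$, or $a_4=\frac13$. In the latter case the complement $236$ of $145$ is light. The inequality $|\ba|>2$ now gives the stated ranges.

Conversely, each entry of the table satisfies the three conditions by inspection.
\end{proof}

\subsection{Chern classes}
Assume that $n\geq5$ and that \eqref{INT} and \eqref{C} hold. Write $M=\overline{\cM}_{0,\ba}$ and $\cX=\cX_{0,\ba}$. The smooth projective variety $M$ is the quotient of an open subset of $(\bp^1)^n$ by $PGL(2,\bc)$. We regard $H^*(\cX,\bq)=H^*(M/\Sigma,\bq)$ as a subring of $H^*(M,\bq)$.

Let $2h_i$ be the first Chern class of the tangent line at $x_i$. The divisor $D_{ij}=\{x_i=x_j\}$, possibly empty, has class $h_i+h_j$. Since $h_i=h_j$ on $D_{ij}$, the class $q=h_i^2$ does not depend on $i$. The bundle $T_M$ is the quotient of the sum of the $n$ tangent lines by the adjoint bundle, which has Chern roots $2h_i,0,-2h_i$. So
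\[c(T_M)=\frac{\prod_i(1+2h_i)}{1-4q}.\]
Put $H=\sum h_i$ and $\eta=\sum a_ih_i$. The Weil-Petersson class $\gamma(\ba)$ of \cite{AMN} is $2\eps\eta$, although we do not need this. The orbifold coordinate transverse to $D_{ij}$ is $(t_i-t_j)^{1-a_i-a_j}$. Therefore
\begin{equation}\label{K}
K_\cX=K_M+\sum_{i<j}(a_i+a_j)D_{ij}=(n-2)\eta+\eps H.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{compact}(2)]
By Proposition~\ref{list} it remains to exclude the ball. Partition $\{2,\dots,n\}$ into sets $S_1,S_2,S_3$ such that each $S_k\cup\{1\}$ is light. If $a_1=\frac16$, take $\{n-1\}$, $\{n\}$ and the rest. Otherwise take $\{2,3\}$, $\{4,5\}$ and the rest. Let $F\cong\bp^1\subset M$ be the curve on which these three clusters are fixed and $x_1$ moves. Then $h_1\cdot F=1$ and $h_j\cdot F=0$ for $j>1$, so \eqref{K} gives
\[K_\cX\cdot F=(n-2)a_1+\eps.\]

Suppose the universal cover is the ball of dimension $n-3$. The lifts of $F$ are intersections of mirrors of reflections, hence complex geodesics. The induced metric on $F$ has cone angles $2\pi(1-a_1-a(S_k))$. The Ricci form of the ball restricts to $(n-2)/2$ times the Ricci form of a complex geodesic. By Gauss-Bonnet,
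\[K_\cX\cdot F=\frac{n-2}2\Big(\sum_{k=1}^3\big(a_1+a(S_k)\big)-2\Big)=(n-2)a_1+\frac{n-2}2\,\eps.\]
This is a contradiction, since $\eps>0$ and $n>4$.
\end{proof}

The next calculation weights each stratum as in McMullen's Gauss-Bonnet formula for cone manifolds \cite{McM}.

\begin{proposition}\label{chern}
If $\cX$ has a finite manifold cover, then
\[c(T_\cX)=\frac{\prod_{i=1}^n(1-\eta-\eps h_i)}{(1-\eta)^2-\eps^2q}.\]
\end{proposition}

\begin{proof}
Write $\cX=[Y/\Lambda]$ with $Y$ smooth and $\Lambda$ finite. MacPherson's Chern class $c_*$ of constructible functions commutes with proper pushforward \cite{Mac}. Apply this to $Y\to M/\Sigma$ and $M\to M/\Sigma$. It shows that $c(T_\cX)$ is Poincar\'e dual to $c_*(\Phi)$, where $\Phi$ is the function on $M$ given by the order of the stabiliser in $\Sigma$ divided by the order of the stabiliser in $\cX$. By \eqref{order}, $\Phi=\prod_S(1-a(S))^{|S|-1}$, the product being over the clusters.

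We use the matrix-tree theorem for rooted forests $T$, with edges directed towards the roots:
\begin{equation}\label{forest}
\sum_T\ \prod_{\text{roots }i}r_i\prod_{\text{edges }i\to j}v_{ij}=\det\Big(\operatorname{diag}\big(r_i+\textstyle\sum_kv_{ik}\big)-(v_{ij})\Big).
\end{equation}
On the vertex set $S$, with $r_i=1$ and $v_{ij}=-a_j$, this equals $(1-a(S))^{|S|-1}$. So
\[\Phi=\sum_T\Big(\prod_{i\to j}(-a_j)\Big)\mathbf{1}_{M_T},\]
where $T$ runs over rooted forests on $\{1,\dots,n\}$ and $M_T$ is the transverse intersection of the $D_{ij}$ over the edges of $T$. By adjunction,
\[c_*(\mathbf{1}_{M_T})=c(T_M)\prod_{i\to j}\frac{h_i+h_j}{1+2h_i}.\]
Put $u=1-\eta$ and $d_i=u-\eps h_i$. Applying \eqref{forest} with $r_i=1+2h_i$ and $v_{ij}=-a_j(h_i+h_j)$ gives
\begin{align*}
(1-4q)\,c(T_\cX)&=\det\big(\operatorname{diag}(d_i)+(a_j(h_i+h_j))\big)\\
&=\Big(\prod_id_i\Big)\Big[\Big(1+\sum_i\frac{a_ih_i}{d_i}\Big)^2-q\Big(\sum_i\frac{a_i}{d_i}\Big)^2\Big],
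\end{align*}
since the second matrix has rank two. We have $1/d_i=(u+\eps h_i)/(u^2-\eps^2q)$. So the square bracket equals
\[\frac{(u+2\eps q)^2-q(2u+\eps)^2}{(u^2-\eps^2q)^2}=\frac{1-4q}{u^2-\eps^2q}.\qedhere\]
\end{proof}

\subsection{A manifold cover in dimension four}

\begin{proposition}\label{cover}
For $\ba=((\frac16)^{[5]},\frac{19}{30},\frac{19}{30})$, the group $\Gamma_\ba$ has a torsion-free subgroup of finite index.
\end{proposition}

\begin{proof}
Let $\Gamma\subset\Gamma_\ba$ be the subgroup of index two which does not exchange $x_6$ and $x_7$. Put $x_6=0$ and $x_7=\infty$. Let $\cB_l$ be the braid group of $l$ points in $\bc^*$. It is generated by half twists $\sigma_1,\dots,\sigma_{l-1}$ and commuting elements $X_1,\dots,X_l$, with $X_{k+1}=\sigma_kX_k\sigma_k$. The element $X_k$ rotates the point of $k$th smallest modulus about $0$. Then
\[\Gamma=\cB_5/\langle\!\langle X_1\cdots X_5,\ \sigma_1^3,\ X_1^5,\ X_5^5\rangle\!\rangle.\]

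\emph{Two projective representations.} Let $\zeta=e^{2\pi\sqrt{-1}/5}$ and $\tau=-e^{2\pi\sqrt{-1}/3}$, so $\tau$ has order $6$. For $l\leq5$, the quotient of $\bc\cB_l$ by $(\sigma_1-1)(\sigma_1+\tau)=0$ and $X_1^5=1$ is a semisimple Ariki-Koike algebra \cite{AK,Ari}. Its simple modules are indexed by tuples $(\lambda^0,\dots,\lambda^4)$ of partitions of total size $l$, and have bases of standard tableaux. On a tableau, $X_k$ acts by $\tau^{k-1}y_k$, where $y_k=\zeta^r\tau^c$ if $k$ lies in a box of $\lambda^r$ of content $c$.

For a set $I$ of fifth roots of unity, let $U_I$ be the $\cB_{|I|}$-module for which $\lambda^r$ is one box if $\zeta^r\in I$ and is empty otherwise. Its basis is indexed by the orderings of $I$. It restricts to the regular representation of the Hecke algebra generated by the $\sigma_k$. For $l=2$, the $U_I$ are all the simple modules of dimension two.

Let $U$ be the module $U_I$ with $|I|=5$, and let $V$ be the module of $((2,2),(1),\emptyset,\emptyset,\emptyset)$. Every removable box of either has content $0$. So $X_5^5$ acts on each as a scalar, as does the central element $X_1\cdots X_5$. We obtain a homomorphism
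\[\Gamma\to PGL(U)\times PGL(V).\]
By Selberg's lemma it is enough to show that its kernel $\mathcal N$ is torsion-free.

By Theorem~\ref{compact}(1), each element of finite order fixes a point of the universal cover. So it lies in the local group of a configuration with $i\leq2$ light points at $0$, $j\leq2$ at $\infty$, and $l=5-i-j\geq1$ in $\bc^*$. This local group contains the reflection group $W=\prod W_S$ as a normal subgroup. The quotient is the group of rotations preserving the $l$ middle points.

Each element $g$ of the local group is represented by some $(g_1,g_2,g_3)\in\cB_i\times\cB_l\times\cB_j$, embedded in $\cB_5$ by three concentric annuli. Up to a twist by a character, $U$ restricts to this subgroup as
\[\bigoplus U_I\otimes U_L\otimes U_J,\]
summed over partitions of the fifth roots of unity into sets of sizes $i,l,j$. If $g\in\mathcal N$, then $g_1$, $g_2$ and $g_3$ act as scalars on every $U_I$, $U_L$ and $U_J$ respectively.

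\emph{Elements of $W$.} Let $g\in\mathcal N\cap W$. We may enlarge $W$ by letting the $l$ middle points coincide, and take $g_2$ to be a word in half twists. It is a scalar in the Hecke algebra, and the character $\sigma_k\mapsto1$ shows that this scalar is $1$. The reflection representation of the middle cluster, or its complex conjugate, is a module over this algebra. So $g_2$ is trivial in $W$.

Suppose $i=2$, and let $S=\{1,2,6\}$, so that $1-a(S)=\frac1{30}$. The group $W_S$ is generated by reflections $\sigma_1$, $X_1$ of orders $3$ and $5$, and has order $1800$ by \eqref{order}. Its reflection representation is therefore irreducible, and is some $U_I$ up to complex conjugation. Hence $g_1$ is a scalar in $W_S$. The invariant $t_6$ has degree $30$ in $w$, so this scalar is a $30$th root of unity. The full twist $X_1X_2$ acts as a primitive $30$th root of unity. Thus for every $i\leq2$ we may take $g_1=(X_1\cdots X_i)^r$. The same argument, with $X_5^{-1}$ in place of $X_1$, gives $g_3=(X_{6-j}\cdots X_5)^{r'}$. We take $r=0$ if $i=0$, and $r'=0$ if $j=0$.

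On $U_I\otimes U_L\otimes U_J$ the element $g$ acts as a fixed constant times $(\prod_{y\in I}y)^r(\prod_{y\in J}y)^{r'}$. Exchanging an element of $L$ with an element of $I$ or $J$ shows that $5$ divides $r$ and $r'$. Factors with $i=1$ or $j=1$ are then trivial, so we can write
\[g=(X_1X_2)^r(X_4X_5)^{r'},\qquad r,r'\in5\bz.\]
The module $V$ has tableaux for which $(y_1,\dots,y_5)$ equals
\[(\zeta,1,\tau^{-1},\tau,1),\qquad(1,\tau,\tau^{-1},1,\zeta),\qquad(1,\tau,\zeta,\tau^{-1},1).\]
The eigenvalues of $g$ on these are proportional to $\tau^{r'}$, $\tau^r$ and $\tau^{r-r'}$. They are equal, so $6$ divides $r$ and $r'$. Both $X_1X_2$ and $X_4X_5$ have order $30$ in $\Gamma$. Hence $g=1$.

\emph{Rotations.} Suppose $g\in\mathcal N$ induces a non-trivial rotation. Since $[g,W]\subset\mathcal N\cap W=1$, the element $g$ centralises $W$. It permutes the middle clusters freely, so they are single points. Deforming them equivariantly to a regular polygon shows that we may take $g_2$ conjugate to $\delta^k$ with $0<k<l$. Here $\delta\in\cB_l$ rotates the polygon by $2\pi/l$.

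So $\delta^k$ is a scalar on $U_L$. The central element $\delta^l$ is also a scalar, and we may assume $k\leq l/2$. If $l\geq3$, then $\delta^{\pm k}$ conjugates $\sigma_1$ to $\sigma_{1+k}$, and these act differently in the regular representation. If $l=2$, then $\delta$ is conjugate to $\sigma_1X_1$, so $\sigma_1$ and $X_1$ would commute on the simple two-dimensional module $U_L$. Both are impossible, and $\mathcal N$ is torsion-free.
\end{proof}

\subsection{Comparison with manifolds of Mostow-Siu type}
For a compact K\"ahler fourfold $Z$ put $e_k=c_k(\Omega_Z)$ and
\[\Theta=8e_1^3-29e_1e_2+45e_3.\]
The Chern number in Theorem~\ref{fourfold} is $\Theta\cdot K_Z$. Given $x\in H^2(Z,\bq)$, define $s_k\in H^{2k}(Z,\bq)$ by $1+\operatorname{ch}(\Omega_Z)=e^x(5+\sum_{k\geq1}s_k/k!)$. Newton's identities give
\begin{equation}\label{theta}
\begin{gathered}
K_Z=5x+s_1,\qquad10c_2-4c_1^2=s_1^2-5s_2,\\
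\Theta=x(5s_2-s_1^2)+15s_3-8s_1s_2+s_1^3.
\end{gathered}
\end{equation}

\begin{proposition}\label{ineq}
If the fourfold $Z$ has Mostow-Siu type, then $\Theta\cdot K_Z\geq0$.
\end{proposition}

\begin{proof}
The pullback of the cotangent bundle of the ball descends to a bundle $\Omega'$ on $Z$. The Chern forms of the Bergman metric show that $1+\operatorname{ch}(\Omega')=5e^x$, where $x$ has a semipositive representative. Let $R_i$ be the components of the ramification divisor, with ramification indices $n_i\geq2$. The normal bundle of a totally geodesic hypersurface has Chern form $-x$, so $R_i\cdot(n_iR_i+x)=0$.

The local form of the map shows that $\Omega_Z/\Omega'$ has Chern character $\sum(e^{-R_i}-e^{-n_iR_i})$. Put $E_i=(n_i-1)R_i$ and $\beta_i=1-1/n_i$, so $\frac12\leq\beta_i<1$. Then
\[s_k=\sum_iE_i^k,\qquad E_i^2=-\beta_ixE_i.\]
Substitution in \eqref{theta} gives
\[\Theta=\sum_i4\beta_i(2\beta_i-1)x^2E_i+\sum_{i<j}(5\beta_i+5\beta_j-2)xE_iE_j+6\sum_{i<j<k}E_iE_jE_k.\]
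All the coefficients are non-negative. Write $E_I=\prod_{i\in I}E_i$, which is an effective class. For $|I|\leq3$,
\[x^{3-|I|}E_I\cdot K_Z=\Big(5-\sum_{i\in I}\beta_i\Big)x^{4-|I|}E_I+\sum_{j\notin I}x^{3-|I|}E_{I\cup\{j\}}\geq0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fourfold}]
Let $Y$ be the manifold cover given by Proposition~\ref{cover}. By Theorem~\ref{compact} it has very strongly negative curvature and is not a ball quotient. By Proposition~\ref{chern}, the choice $x=\eta$ gives
\[s_1=\eps H,\qquad s_2=5\eps^2q,\qquad s_3=\eps^3qH.\]
So \eqref{theta} gives
\[10c_2-4c_1^2=\eps^2(H^2-25q),\qquad\Theta=(10c_2-4c_1^2)(\eps H-\eta).\]
The divisor $D_{67}$ is empty, so $h_6+h_7=0$ and $\eta=H/6$. Also $\eps=1/10$. Thus $K_Y=\frac{14}{15}H$ and $\eps H-\eta=-\frac1{14}K_Y$. Therefore
\[8c_1^4-29c_1^2c_2+45c_1c_3=-\tfrac1{14}(10c_2-4c_1^2)\,c_1^2.\]
The class $K_Y$ is ample. By Yau's theorem \cite{Yau}, $(10c_2-4c_1^2)c_1^2\geq0$, with equality only for ball quotients. So the Chern number is negative for $Y$, and for each finite unramified cover $Y'$.

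By Siu's theorem \cite{Siu}, a compact K\"ahler manifold homotopy equivalent to $Y'$ is biholomorphic to $Y'$ or to its conjugate. It therefore has the same Chern numbers. By Proposition~\ref{ineq} it does not have Mostow-Siu type.
\end{proof}

\subsection{Powers of half twists}
\begin{proof}[Proof of Corollary~\ref{groups}]
For $n$ equal weights $\frac12-\frac1k$ we have $m_{ij}=k$ and $\Gamma_\ba=\Gamma_{n,k}$. The conditions $|\ba|>2$ and \eqref{C} hold for $(n,k)=(7,5)$, and for $n=5$ and $k\geq11$. So Theorem~\ref{compact} gives the first statement.

Consider a homomorphism $\Gamma_{7,5}\to PGL(5,\bc)$. Its pullback to the Artin braid group $B_7$ lifts to $SL(5,\bc)$, because $H^2(B_7,\bz/5)=0$. By Formanek's classification \cite{For}, an irreducible representation of $B_7$ of dimension between $2$ and $5$ is a twist of the five-dimensional factor of the Burau representation at a primitive seventh root of unity $t$. There a half twist has two eigenvalues with ratio $-t$, so its fifth power is not a scalar. All composition factors of the lift are therefore one-dimensional, and the image is solvable.

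The mapping class group of the seven-pointed sphere has abelianisation $\bz/6$, generated by a half twist. So $\Gamma_{7,5}$ is perfect, and the image is trivial.
\end{proof}

\end{document}
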